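# Sharp linear inviscid damping for vortices without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove linear inviscid damping, with rates, for a general class of steady planar Euler vortices whose streamlines are not circles. The velocity decays exactly like $t^{-1}$. The finer behaviour depends on one number $\mu$ attached to the vortex core. For $\mu>0$ the stream function decays exactly like $t^{-2}$. Damping with finitely many exceptional modes holds for all $\mu>-1$, and this threshold is sharp.

## 1. Introduction

Let $\mathcal O\subset\mathbb R^2$ be smooth, bounded and simply connected. Let $u_*=\nabla^\perp\Psi$ be a steady Euler flow, with $\Psi\in C^\infty(\overline{\mathcal O})$, $\Delta\Psi=F(\Psi)$, $F$ smooth and $\Psi|_{\partial\mathcal O}=0$. The linearized equation is
$$\partial_t\omega+\mathcal L\omega=0,\qquad \mathcal L\omega=u_*\cdot\nabla(\omega-F'(\Psi)\psi),\tag{1}$$
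where $\Delta\psi=\omega$, $\psi|_{\partial\mathcal O}=0$ and $u=\nabla^\perp\psi$.

### Previous results

Optimal decay rates are known for monotone shear flows (Zillinger [13], Wei–Zhang–Zhao [10]) and for non-monotone ones ([11], Beekie–Chen–Jia [2]). They are also known for radial vortices (Bedrossian–Coti Zelati–Vicol [1], Ren–Wang–Wei–Zhang [9]). In these cases a Fourier transform reduces (1) to one-dimensional problems.

For classes of flows with no such reduction, Lin–Xu [7] and Lin–Zeng [8] proved decay in time average, without a rate. The first rates for a genuinely two-dimensional flow are due to Dahne and Jia [3]. They proved optimal damping and vorticity depletion for the dipole $\cos x+\cos y$ on the torus, whose cores are circular to leading order.

To my knowledge, no rate was known for a general class of non-radial vortices. We treat such a class, allowing elliptical cores and a wall. We do not allow separatrices, so our theorem does not contain [3].

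### Results

We make three assumptions.

**(H1)** The only critical point of $\Psi$ in $\overline{\mathcal O}$ is a nondegenerate minimum $x_0\in\mathcal O$.

The streamlines are then closed, with period $2\pi/\Omega(\Psi)$. Let $\Omega_c$ and $\Omega_w$ be the frequencies at the centre and at the wall.

**(H2)** On $[\Psi(x_0),0]$, $\Omega'$ does not vanish and $F'$ does not change sign.

**(H3)** $\mathcal L$ has no eigenvalue in $\Sigma_*=\bigcup_{k\in\mathbb Z\setminus0}ik\operatorname{Ran}\Omega$.

In (H3), eigenfunctions have zero time average on streamlines and satisfy $|x-x_0|\omega\in L^2$. By Hardy's inequality they have finite energy. This is the usual hypothesis of no embedded eigenvalues. Put
$$\mu=\frac{2F'}{\Omega'}(\Psi(x_0)).$$
For radial vortices, $\mu=8$.

**Theorem 1.** Assume (H1)–(H3) and $\mu>-1$. The spectrum of $\mathcal L$ on $L^2$ outside $\Sigma_*$ is a finite set. The range of its Riesz projection $\Pi$ is the sum of $\ker\mathcal L$ and a finite-dimensional space. If $\Pi\omega_0=0$, the following hold.

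1. We have $\|\omega\|_{L^\infty_tL^2}+\|u\|_{L^2_tL^2}\lesssim\|\omega_0\|_{L^2}$, and $e^{tu_*\cdot\nabla}\omega(t)$ converges in $L^2$ as $t\to\pm\infty$. If $\omega_0\ne0$, then $\liminf|t|\|u(t)\|_{L^2}>0$ and $\liminf t^2\|\psi(t)\|_{L^2}>0$.
2. We have $\|u(t)\|_{L^2}\lesssim\langle t\rangle^{-1}\|\omega_0\|_{H^1}$.
3. For $0<\gamma<\gamma_*:=\min(1,\sqrt{1+\mu})$,
$$\|\psi(t)\|_{L^2}+\|u(t)\cdot\nabla\Psi\|_{L^2}\lesssim\langle t\rangle^{-1-\gamma}\|\omega_0\|_{H^2}.$$
4. If $\mu>0$, the same quantity is $\lesssim\langle t\rangle^{-2}\|\omega_0\|_{H^3}$.

By part 1, the rates in parts 2 and 4 are optimal. I do not prove that $\gamma_*$ is optimal when $\mu<0$.

**Theorem 2.** Assume (H1), (H2), $\Omega_c<2\Omega_w$ and $\mu<-1$. Then $\mathcal L$ has infinitely many imaginary eigenvalues outside $\Sigma_*$, accumulating at $i\Omega_c$.

**Theorem 3.** In each case below, the hypotheses of Theorem 1 hold and $\Pi\omega_0$ is steady. Thus every solution converges to a steady solution at the stated rates.

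- **(a)** The solution of $\Delta\Psi=1$ in $\mathcal O$ satisfies (H1) and (H2), and $F=1+\epsilon F_1$ with $F_1$ monotone and $\epsilon$ small. Such domains exist arbitrarily near every non-circular ellipse.
- **(b)** $\mathcal O$ is the component of $0$ in $\{|x|^2+\frac23\eta\operatorname{Re}(x_1+ix_2)^3<1\}$, and $F=2+\tau\eta^2\Psi$, with $\tau<16/27$ fixed and $\eta\neq0$ small. As $\eta\to0$, $\mu\to24\tau/(3\tau-16)$, which takes every value in $(-1,8)$.
- **(c)** $F,F'>0$, $\mathcal O$ is a small centrally symmetric deformation of a disc, and (1) is restricted to even functions.

Cases (a) and (b) persist under small smooth deformations of $\mathcal O$, so they need no symmetry. For $16/27<\tau<16/3$, the flows in (b) satisfy the hypotheses of Theorem 2.

### Method

We follow Wei, Zhang and Zhu [12]. A compactness argument, originating in [11], gives a limiting absorption principle. This gives space-time estimates, and a vector field turns these into decay rates. Two changes are needed.

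First, the vector field of [12] has a commutator of size $t$ with $\Delta$ when the streamlines are not circles. We use a scaling field instead, applied to the resolvent. It is related to the conjugate operator of [4] and to Jia's good derivative [6].

Second, the nonlocal term is not a compact perturbation at the core. An exact averaging identity reduces an elliptical core to a radial Rayleigh–Kuo equation, with $\mu$ playing the role of the Coriolis parameter in [12]. Our weights, and the subtraction in Section 7, follow ideas in [5].

## 2. Normal form

By the Morse lemma, continued along gradient lines, we identify $\overline{\mathcal O}$ with the closed unit disc $\bar B$ so that $\Psi$ is affine in $r^2$. Let $J$ be the Jacobian and $\bar J$ its angular mean. Replace $\theta$ by $\theta+\partial_\theta^{-1}(J/\bar J-1)$, using the mean-zero primitive, which is smooth on $\bar B$. The Jacobian becomes radial. Hence $u_*\cdot\nabla=\Omega\partial_\theta$, with $\Omega$ smooth in $\Psi$.

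By (H2) we can change the radius so that
$$\Omega=\kappa V,\qquad V=\sigma+r^2,\qquad\kappa=\Omega_w-\Omega_c,\qquad\sigma\notin[-1,0].$$
Call the coordinates $y$. Write $dx=j(r)dy$ and $w=j\omega$. Then $\psi=-Gw$, where $G$ is the Dirichlet inverse of $-\operatorname{div}(a\nabla)$ and $a=j(\partial_xy)(\partial_xy)^T$. Note that $\det a=1$.

Since $j\Omega=\partial_r\Psi/r=2\kappa/\Omega'$, equation (1) in the time $\kappa t$ reads
$$i\partial_tw=Hw,\qquad H=H_0+bDG,\qquad H_0=VD,\qquad D=-i\partial_\theta.$$
Here $b=2F'/\Omega'$ is smooth, radial, of one sign, and equal to $\mu$ at the origin. We treat $t\to+\infty$; the other direction is symmetric.

Let $v_k$ denote the angular Fourier coefficients, and put $P_kv=v_ke^{ik\theta}$. Let $X=\{w\in L^2(B):P_0w=0\}$ and $\Sigma=\bigcup_{k\ne0}k[\sigma,\sigma+1]$. Write $R=(H-z)^{-1}$ and $R_0=(H_0-z)^{-1}$.

Since $bDG$ is compact, the spectrum of $H|_X$ off $\Sigma$ consists of isolated eigenvalues of finite multiplicity. For $z\notin\Sigma\cup\{0\}$,
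$$R_0f=\frac{i}{V(1-e^{2\pi iz/V})}\int_0^{2\pi}e^{iz\tau/V}f(r,\theta-\tau)\,d\tau .$$
Together with $R=R_0-R_0bDGR$, this shows that $R(z)$ preserves every $H^n(B)$ off the spectrum.

### The resolvent on the cylinder

Put $s=\log r$ and $\mathcal C=(-\infty,0)\times\mathbb T$. Unless another space is indicated, $\nabla$, $\operatorname{div}$, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $\mathcal C$. Primes on functions of $s$ denote $\partial_s$. The product in $L^2(B)$ is $(\cdot,\cdot)$.

Write $a$ in the polar frame, where all its $(s,\theta)$-derivatives are bounded, and set $\mathcal A=-\operatorname{div}(a\nabla)$. Dirichlet integrals are conformally invariant, so $\mathcal AGw=r^2w$.

Let $Q=Q(z)$ annihilate mode $0$ and multiply mode $k\neq0$ by
$$q_k=\frac{r^2}{r^2-c_k},\qquad c_k=\frac zk-\sigma .$$
Then $r^2R_0Df=Qf$. If $w=R(z)Df$ and $\varphi=Gw$, then
$$r^2w=\mathcal A\varphi=Q(f-b\varphi),\qquad\text{that is,}\qquad M\varphi:=(\mathcal A+bQ)\varphi=Qf.\tag{2}$$

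For $z\notin\mathbb R$ define
$$\delta=\min(1,\inf_k|c_k|),\qquad\rho=(r^2+\delta)^{1/2},\qquad L=\log\big(2+\operatorname{dist}(z,(\sigma+1)\mathbb Z)^{-1}\big),$$
$$\|v\|_{1,\gamma}=\|\rho^\gamma\nabla v\|,\qquad\|W\|_{-1,\gamma}=\sup\{|\langle W,\zeta\rangle|:\zeta\in H_0^1(B),\ \|\zeta\|_{1,-\gamma}\le1\}.$$
We omit $\gamma$ when it is zero.

We use the following rule throughout. On nonzero modes, a diagonal multiplier with $|\beta_k|+|\beta_k'|\lesssim\rho^p$ commutes with $Q$ and satisfies $\|\beta v\|_{\pm1,\gamma}\lesssim\|v\|_{\pm1,\gamma+p}$. This follows from $|v_k|\le|kv_k|$ and duality.

## 3. Free estimates

For $v\in H^1(\mathbb R_-)$ put $|v|_k^2=\int(|v'|^2+k^2|v|^2)\,ds$. Also put
$$\Gamma(h)^2=\sum_{k\neq0}|k|\Big|\int q_kh_ke^{|k|s}ds\Big|^2 .$$

**Lemma 4.** For $z\notin\mathbb R$ and $k\ne0$,
$$\Big|\int q_kv\bar\zeta\,ds\Big|\lesssim\frac L{|k|+|z|}\,|(r/\rho)v|_k\,|\zeta|_k.\tag{3}$$
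If $v(0)\zeta(0)=0$, the factor $L$ can be omitted, and the integral is also at most $C|k|^{-1}|v|_k|\zeta|_k$ with $C$ absolute. For $f$ independent of $z=\lambda+i\varepsilon$, uniformly in $\varepsilon\ne0$,
$$\int\|Qf\|_{-1}^2d\lambda\lesssim\|f\|_{L^2(B)}^2,\qquad\int\Gamma(f)^2d\lambda\lesssim\|Df\|^2_{L^2(B)}.\tag{4}$$

*Proof.* If $|c_k|\ge10$, use $|q_k|\le2r^2/|c_k|$ and $|k|+|z|\lesssim|kc_k|$.

Otherwise $|z|\lesssim|k|$. Put $s_c=\frac12\log c_k$ and $x=s-\operatorname{Re}s_c$. Then
$$q_k=1_{x>0}+\frac{1_{|x|<1}}{2(s-s_c)}+O(e^{-2|x|}).\tag{5}$$
The first and last terms are $O(r^2/\rho^2)$, so Cauchy–Schwarz handles them. For $n\in H^1(\mathbb R)$ and $0<\epsilon\le1$,
$$\Big|\int_{|x|<1}\frac{n\,ds}{s-s_c}\Big|\lesssim\epsilon^{-1/2}\|n\|_{L^2(|x|<2)}+\epsilon^{1/2}\|n'\|_{L^2(|x|<2)}.\tag{6}$$
Indeed, use Cauchy–Schwarz on $|x|>\epsilon$. On $|x|<\epsilon$, subtract the value of $n$ at $x=0$ and use $|\int_{|x|<\epsilon}(s-s_c)^{-1}ds|\le\pi$.

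On the half-line, extend $n$ by zero if it vanishes at $s=0$. If it does not, subtract its value at the point of $\{s\le0\}$ nearest to $x=0$. Truncating the last integral at $s=0$ then costs a factor $1+\log_+(\epsilon/|s_c|)$. For $\epsilon=1/|k|$ this factor is $O(L)$.

Now take $n=v\bar\zeta$ and $\epsilon=1/|k|$. Since $\|v\|_\infty\lesssim|k|^{-1/2}|v|_k$, and $r\approx\rho$ on $|x|<2$, we obtain (3).

For bounded $e(s)$, the integral $\int q_kf_ke\,ds$ is a Cauchy integral in the variable $r^2$. Plancherel's theorem gives
$$\int\Big|\int q_kf_ke\,ds\Big|^2d\lambda\lesssim|k|\,\|e\|_\infty^2\int_0^1|f_k|^2r\,dr.$$
Taking $e(s)=\exp(|k|s)$ gives the second bound in (4). Taking $e(s)=\sin ps$ and integrating against $dp/(p^2+k^2)$ gives the first. ∎

We may apply (3) to $\rho^\gamma v$ and $\rho^{-\gamma}\zeta$, for any $\gamma$. In particular,
$$|z|\|Qv\|_{-1,\gamma}+\|DQv\|_{-1,\gamma}\lesssim\|r\rho^{\gamma-1}\nabla v\|\le\|v\|_{1,\gamma},\qquad\Gamma(v)\lesssim L\|v\|_1.\tag{7}$$
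The last $L$ can be omitted if $v|_{\partial B}=0$.

## 4. The limiting absorption principle

We start with the model at the core. The Liouville argument adapts the one at critical points in [12, §3.1].

**Lemma 5.** Let $k\ne0$, $\gamma\le0$ and $\gamma^2<k^2+\mu$. On $\mathbb R_s$ put $q=r^2/(r^2-c)$, $\mathcal M_c=-\partial_s^2+k^2+\mu q$ and $\rho^2=r^2+|c|$. Uniformly in $c\notin\mathbb R$,
$$\|\rho^\gamma v\|_{H^1(\mathbb R)}\lesssim\|\rho^\gamma\mathcal M_cv\|_{H^{-1}(\mathbb R)}\qquad(v\in H^1(\mathbb R)).$$

*Proof.* By translation assume $|c|=1$. With $\tilde v=\rho^\gamma v$,
$$\operatorname{Re}\langle\rho^\gamma\mathcal M_cv,\tilde v\rangle=\int|\tilde v'|^2+(k^2-\gamma^2r^4\rho^{-4}+\mu\operatorname{Re}q)|\tilde v|^2 .$$
The potential converges exponentially to positive limits at both ends. So (5), and (6) with small $\epsilon$, give
$$\|\tilde v\|_{H^1}\lesssim\|\rho^\gamma\mathcal M_cv\|_{H^{-1}}+\|e^{-|s|}\tilde v\|_{L^2}.$$

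If the lemma fails, compactness therefore yields $v\ne0$ with $\rho^\gamma v\in H^1$ and $\mathcal M_cv=0$, where $|c|=1$. For $c=1$, $q$ means its principal value plus $\pm i\pi/2$ times the Dirac mass at $0$.

At $+\infty$ there is a basis of solutions asymptotic to $\exp(\pm\sqrt{k^2+\mu}\,s)$. The growing one is excluded, so $v\in H^1$. Pair the equation with $v$. We may assume $\mu\neq0$, since otherwise $v=0$ at once.

- If $c\notin\mathbb R$, the imaginary part gives $v=0$.
- If $c=-1$, then $k^2+\mu q>0$, so $v=0$.
- If $c=1$, the imaginary part gives $v(0)=0$, so $v\in H^2$ by Hardy's inequality. On one half-line $\mu q>0$, and the energy identity there gives $v=0$. Hence $v'(0)=0$. Near $0$ we have $|v''(s)|\lesssim|v(s)/s|\le\sup_{|s'|\le|s|}|v'(s')|$, so Gronwall's inequality gives $v\equiv0$.

Each case is a contradiction. ∎

We also need a weighted singular integral bound. Suppose $T$ is bounded on $L^2(\mathbb R^2)$ and has kernel $O(|y-y'|^{-2})$ off the diagonal. Between the annuli $|y|\approx2^i$ and $|y|\approx2^j$ its norm is $O(2^{-|i-j|})$. Schur's test gives, uniformly in $\delta\geq0$,
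$$\|\rho^\gamma TY\|_{L^2(\mathbb R^2)}\lesssim\|\rho^\gamma Y\|_{L^2(\mathbb R^2)},\qquad|\gamma|<1.\tag{8}$$
This applies to Fourier multipliers that are homogeneous of degree zero and smooth off the origin. It also applies to $\nabla_yG\operatorname{div}_y$, whose kernel bound follows from the Green function of the disc and the Riemann map of $\mathcal O$. Thus
$$\|v\|_{1,\gamma}\lesssim\|\mathcal Av\|_{-1,\gamma},\qquad v\in H^1_0(B),\ |\gamma|<1.\tag{9}$$

**Proposition 6.** Under the hypotheses of Theorem 1, $H|_X$ has finitely many eigenvalues. Let $U$ be a conjugation-invariant open set containing them. For $|\gamma|<\gamma_*$, $z\notin\mathbb R\cup U$ and $v\in H^1(B)$,
$$\|v\|_{1,\gamma}\lesssim\|M(z)v\|_{-1,\gamma}+\|v\|_{H^{1/2}(\partial B)}.\tag{10}$$

*Proof.* By (7), we may subtract an extension of the boundary value supported in $r\ge1/2$. So assume $v\in H_0^1$. The operator $M(z)$ is Fredholm of index zero, and $M(z)^*=M(\bar z)$. By duality we may assume $\gamma\le0$.

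For large $|z|$, (10) follows from (7) and (9). It remains to prove it near each $z_0\in\mathbb C$ that is not an eigenvalue.

*Step 1: the core.* Let $v$ be supported in $r\le r_0$, with $r_0$ small. If $z_0\notin\sigma(\mathbb Z\setminus0)$, all the $q_k$ are $O(r^2)$ there, and (9) gives (10).

Suppose $z_0=k\sigma$, so that $\delta=|c_k|$ for $z$ near $z_0$. Let $a_0$ be the Cartesian matrix $a$ at the origin. Let $\mathcal A^0$ be the operator with this frozen coefficient, and set $M^0=\mathcal A^0+\mu q_kP_k$. The other $q_l$ are $O(r^2)$, so
$$\|(M-M^0)v\|_{-1,\gamma}\lesssim\|r\rho^\gamma\nabla v\|.\tag{11}$$

Take $\xi=\xi_k(s)e^{ik\theta}$ with $\xi_k\in C_c^\infty(\mathbb R)$. On $\mathbb R^2$ define $\hat\zeta(p)=\mathfrak m(p)\hat\xi(p)$, where $\mathfrak m(p)=|p|^2/(a_0p\cdot p)$. The angular mean of $\mathfrak m$ is $(\det a_0)^{-1/2}=1$, and the Fourier transform preserves angular modes. This gives the averaging identity
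$$P_k\zeta=\xi,\qquad\operatorname{div}_y(a_0\nabla_y\zeta)=\Delta_y\xi.\tag{12}$$
Consequently $\langle M^0v,\zeta\rangle=2\pi\int(\mathcal M_{c_k}v_k)\bar\xi_k\,ds$.

Subtract from $\zeta$ its mean over $\frac12<r<1$, and cut it off in that annulus. The pairing is unchanged. By (8) and Poincaré's inequality, the resulting function in $H^1_0$ has $\|\cdot\|_{1,-\gamma}$ norm $\lesssim\|\rho^{-\gamma}\xi_k\|_{H^1(\mathbb R)}$. Lemma 5 now gives
$$\|P_kv\|_{1,\gamma}\lesssim\|M^0v\|_{-1,\gamma}.\tag{13}$$
Combining (7), (9), (11) and (13) yields $\|v\|_{1,\gamma}\lesssim\|Mv\|_{-1,\gamma}+r_0\|v\|_{1,\gamma}$. The last term is absorbed.

*Step 2: localization.* Let $v$ be supported in $r\ge r_0/2$. Then
$$|\langle bQv,v\rangle|\le\epsilon\|v\|_1^2+C_\epsilon\|v\|^2_{L^2(B)},$$
by (3) for large $|k|$ and by (5), (6) for the remaining modes. Radial cutoffs commute with $Q$, and their commutators with $\mathcal A$ map $L^2$ to $H^{-1}$. With Step 1, this gives for every $v\in H^1_0$
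$$\|v\|_{1,\gamma}\lesssim\|Mv\|_{-1,\gamma}+\|v\|_{L^2(B)}.$$

*Step 3: compactness.* Suppose $z_n\to z_0$ within one half-plane, $\|v^n\|_{1,\gamma}=1$ and $\|M(z_n)v^n\|_{-1,\gamma}\to0$. Since $\gamma\le0$, Step 2 gives a weak $H^1_0$ limit $v\ne0$. If $z_0\notin\Sigma$, then $M(z_0)v=0$, so $z_0$ is an eigenvalue.

Let $z_0\in\Sigma$. Test against functions in $C_c^\infty(\mathcal C)$ with finitely many modes, which are dense in $H_0^1(B)$. Plemelj's formula gives $M(z_0\pm i0)v=0$. Pairing with $v$ and taking the imaginary part gives
$$\sum_{k:\,0<c_k<1}\operatorname{sgn}(k)\,(b|v_k|^2)\big|_{r^2=c_k}=0 .$$
All these $k$ have the same sign, because $kV=z_0$ at $r^2=c_k$ and $V\ne0$. Since $b$ has one sign, $bv_k$ vanishes at each such radius.

Only finitely many $q_k$ are singular, and the others are uniformly bounded. Hardy's inequality therefore gives $W=-bQ(z_0)v\in L^2(\mathcal C)$. Then $w=r^{-2}W$ is an eigenfunction with $rw\in L^2(B)$ and $Gw=v$. This contradicts (H3).

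Finally, these local estimates extend by continuity to real $z\notin\Sigma$. Hence eigenvalues accumulate neither on $\Sigma$ nor at infinity. ∎

## 5. Space-time estimates: proof of part 1

Since $H$ maps into $X$, its spectrum off $\Sigma$ consists of $0$ and the eigenvalues of $H|_X$. Moreover $\ker\Pi\subset X$, and $H$ maps $\operatorname{Ran}\Pi$ into the finite-dimensional space $\Pi X$. This proves the spectral assertions. The projection $\Pi$ is bounded on each $H^n$, so it suffices to prove the upper bounds for smooth data.

From now on $U$ is a small neighbourhood of this finite spectrum, at positive distance from $\Sigma$. On $\ker\Pi$, $R(z)$ is holomorphic near $\bar U$.

Let $w(0)=Df\in\ker\Pi$. By (2), (4) and (10), $GR(z)Df$ belongs to the $H^1_0$-valued Hardy space of the upper half-plane. The Paley–Wiener theorem gives
$$\|Gw\|_{L^2_tH^1}\lesssim\|w(0)\|_{L^2}.$$

By Plancherel, (4) also says that $\|De^{-itH_0}f\|_{L^2_tH^{-1}}\lesssim\|f\|_{L^2}$. Apply the dual estimate to
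$$e^{itH_0}w(t)=w(0)-i\int_0^te^{it'H_0}D(bGw)\,dt'.$$
This gives boundedness and convergence to a limit $w_+$.

The group is bounded on $\ker\Pi$ in both time directions, so $w_+\ne0$ if $w(0)\neq0$. Choose $g\in C_c^\infty(B)$ with $(w_+,g)\ne0$. Then $(w(t),e^{-itH_0}g)\to(w_+,g)$, while $\|e^{-itH_0}g\|_{H^n}\lesssim t^n$. The cases $n=1,2$ give the lower bounds. ∎

## 6. The scaling field: proof of part 2

### Reduction to the resolvent

Let $f,g\in X$ be smooth, with $Df\in\ker\Pi$ and $g|_{\partial B}=0$. We will prove, for $t\ge1$,
$$|(e^{-itH}Df,g)|\lesssim\begin{cases}t^{-1}\|f\|_{H^1}\|g\|_{H^1},\\ t^{-1-\gamma}\|f\|_{H^2}\|g\|_{H^2},&0<\gamma<\gamma_*,\\ t^{-2}\|f\|_{H^3}\|g\|_{H^2},&\mu>0.\end{cases}\tag{14}$$
These Sobolev norms are on $B$. Taking $f=D^{-1}w(0)$ gives the claimed bounds for $u$ and $\psi$.

For $u\cdot\nabla\Psi=\Omega\partial_\theta Gw$, let $\|\cdot\|_*$ be the norm dual to $H^2\cap H_0^1$. Commuting $D$ with the elliptic operator, and using $VDw=Hw-bDGw$, gives
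$$\|DGw\|_{L^2(B)}\lesssim\|Dw\|_*+\|w\|_*\lesssim\|Hw\|_*+\|w\|_*.$$
The term $Hw$ is covered by (14) with $f=Vw(0)+b(1-P_0)Gw(0)$. So (14) implies parts 2–4.

Put $\tilde g=bg$. By (2),
$$(R(z)Df,g)=(R_0(z)Df,g)-I(z),\qquad I=\langle Q\varphi,\tilde g\rangle .$$

For the free evolution, put $n_k=f_k\bar g_k$. One integration by parts gives
$$|(e^{-itH_0}Df,g)|\lesssim t^{-1}\sum_k\Big|\int e^{-itkr^2}n_k'\,ds\Big|\lesssim t^{-1}\|f\|_1\|g\|_1.$$
Split the integral at $r^2=1/t$ and integrate by parts again in the outer piece. For $0<m\le1$ this gives
$$|(e^{-itH_0}Df,g)|\lesssim t^{-1-m}\sum_k\int r^{-2m}(|n_k'|+|n_k''|)\,ds.\tag{15}$$

By Fourier inversion, the contribution of $I$ at time $t$ is at most
$$Ct^{-j}\int|\partial_z^jI(\lambda+i\varepsilon)|\,d\lambda,\qquad\varepsilon=1/t,\quad j=1,2.\tag{16}$$
Near $\bar U$, $I$ is holomorphic and $O(\|Df\|_{L^2}\|g\|_{L^2})$. So we integrate only over $z\notin U$. There, if $k\sigma$ is the nearest point of $\sigma(\mathbb Z\setminus0)$,
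$$|z|\approx|k|,\qquad\delta\approx(|\lambda-k\sigma|+\varepsilon)/|k|.\tag{17}$$

### Commutation

Fix the point $z$ at which we estimate, and freeze $\delta$ at its value there. Let $\chi$ be a fixed smooth function of $r^2/\delta$, equal to $0$ for $r^2\le\delta/4$ and to $1$ for $r^2\ge\delta/2$. Define
$$\alpha=\frac{\chi V}{2r^2},\qquad S=z\partial_z+\alpha\partial_s,\qquad\tilde S=S+\alpha'.$$
Where $\chi=1$, we have $S=z\partial_z+V\partial_V$. This field is tangent to all the resonances $z=kV$ at once.

Direct computation gives $\tilde Sq_k=\beta_kq_k$ and $\tilde S^2q_k=(\beta_k^2+S\beta_k)q_k$, where
$$\beta_k=\alpha'+2\alpha-\chi+(1-\chi)\frac{c_k+\sigma}{r^2-c_k}.$$
On the support of $1-\chi$ we have $|r^2-c_k|\ge|c_k|/2\geq\delta/2$. Hence $\alpha,\beta_k=O(\rho^{-2})$ and $S\beta_k=O(\rho^{-4})$. The same bounds hold for all $s$-derivatives, uniformly in $k$.

Also,
$$\tilde S\operatorname{div}(a\nabla v)=\operatorname{div}(a\nabla Sv+a_1\nabla v),\qquad a_1=\alpha\partial_sa+\alpha'\operatorname{diag}(-a^{ss},a^{\theta\theta}).$$
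The same formula applied to $a_1$ defines $a_2$. We have $a_j=O(\rho^{-2j})$ with all derivatives.

Put $\varphi^{(j)}=S^j\varphi$ and $h=f-b\varphi$. Applying $\tilde S$ to (2) gives
$$M\varphi^{(1)}=\operatorname{div}(a_1\nabla\varphi)+Q(\beta h+\alpha f'-\alpha b'\varphi),\qquad\varphi^{(1)}|_{\partial B}=\alpha\varphi'.\tag{18}$$

We need two facts at the wall. First, differentiating $\mathcal A\varphi=Qh$ in $\theta$ and using (9) gives
$$\|D\varphi\|_{1,\gamma}\lesssim\|\varphi\|_{1,\gamma}+\|DQh\|_{-1,\gamma},\qquad|\gamma|<1.\tag{19}$$
Second, if $-\operatorname{div}Y=Qh$ for any $Y$ and $h$, then
$$\|Y^s\|_{H^{1/2}(\partial B)}\lesssim\|Y\|+\|DY\|+\Gamma(h).\tag{20}$$
To see this, multiply mode $k$ by $e^{ns}$ with $n=\max(1,|k|)$, and integrate by parts. This gives $|Y_k^s(0)|\lesssim n^{1/2}\|Y_k\|+|\int q_kh_ke^{ns}ds|$.

### The first derivative

Fix $0<\gamma<\gamma_*$ and define
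$$N(f)=|z|^{-1}\delta^{\frac{\gamma-1}2}\|r\rho^{-1-\gamma}\nabla f\|+\|Q(r^{-1}f')\|_{-1}+\|QDf\|_{-1}+\Gamma(f).$$
Let $N^*$ be the same expression at $\bar z$. We claim that
$$\int N(f)^2\frac{d\lambda}{|z|}\lesssim\|f\|_1^2,\tag{21}$$
and likewise for $N^*$. For the last three terms this is (4). For the first, use Fubini, (17), and
$$\sum_{k\ne0}k^{-2}\int_0^\infty\frac{\delta^{\gamma-1}r^2\,d\delta}{(r^2+\delta)^{1+\gamma}}\lesssim1.$$

By (10) and (7),
$$\|\varphi\|_{1,-\gamma}\lesssim\|Qf\|_{-1,-\gamma}\lesssim\delta^{\frac{1-\gamma}2}N(f).$$
By (7), (19), and (20) with $Y=a\nabla\varphi$, we have $\|\varphi'\|_{H^{1/2}(\partial B)}\lesssim N(f)$. No logarithm appears, because $b\varphi$ vanishes at the wall.

Apply (10) to (18). Since $\rho^{\gamma-2}\le\delta^{\gamma-1}\rho^{-\gamma}$ and $\rho^\gamma r|\alpha|\lesssim\delta^{(\gamma-1)/2}$, we get
$$\|\varphi^{(1)}\|_{1,\gamma}\lesssim\delta^{\frac{\gamma-1}2}N(f).$$

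If $n$ vanishes at $s=0$, then $z\partial_z\int n\,ds=\int\tilde Sn\,ds$. Hence
$$z\partial_zI=\langle Q\varphi^{(1)},\tilde g\rangle+\langle Q\beta\varphi,\tilde g\rangle+\langle Q\varphi,\alpha\tilde g'\rangle.\tag{22}$$
Bound the first two terms by (3), placing the weight $r\rho^{-1-\gamma}$ on $\tilde g$. Bound the third by $\|\varphi\|_{1,-\gamma}\|Q^*(\alpha\tilde g')\|_{-1,\gamma}$. Each term is $\lesssim N(f)N^*(\tilde g)$.

Now (21) and (16) give the first line of (14). ∎

## 7. The second commutation: proof of parts 3 and 4

Let $\zeta_k$ solve $\mathcal A\zeta_k=0$ in $B$, with boundary value $\alpha^2e^{ik\theta}/a^{ss}$. This boundary value does not depend on $z$. Put $z_k=k(\sigma+1)$ and
$$E_k(z)=(R(z)D(b\zeta_k),g),\qquad E(z)=\sum_{k\ne0}\frac{kE_k(z)}{z^2(z_k-z)}\,f_k|_{s=0}.$$

**Lemma 7.** Let $0<\gamma<\gamma_*$, $\gamma\le\tilde\gamma\le2\gamma$ and $m=(\gamma+\tilde\gamma)/2$. Near the fixed point $z$, let $\varphi$ be smooth, holomorphic in $z$ and zero on $\partial B$. Suppose that
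$$-\operatorname{div}(a\nabla\varphi+Z)=Q(f-b\varphi),$$
where $Z$ and its derivatives in $s$, $\theta$ and $\log z$ are $O(r^2)$. Suppose also that at $z$
$$\|\varphi\|_{1,-\tilde\gamma}+\sum_{i=1,2}\big(\|r^{-\tilde\gamma}\nabla^if\|+\|r^{-\gamma}\nabla^i\tilde g\|\big)\lesssim1.$$
Then $I=\langle Q\varphi,\tilde g\rangle$ satisfies
$$|\partial_z^2I-E|\lesssim|z|^{-3}L^2\delta^{m-2}+|z|^{-2}\delta^{m-3/2}\Theta,\tag{23}$$
where $\Theta=\|Q(r^{-1-\tilde\gamma}f'')\|_{-1}+\|Q^*(r^{-1-\gamma}\tilde g'')\|_{-1}$.

*Proof.* Since $\tilde\gamma<2$, $Z$ obeys every bound used below for $a\nabla\varphi$ and its commutator terms. We omit it.

*First-order bounds.* By (19) and (7), $\|D\varphi\|_{1,-\gamma}\lesssim1$. Differentiating once more in $\theta$ gives $\|D^2\varphi\|_1\lesssim1$. Then (20), applied to $a\nabla\varphi$ and its $\theta$-derivative, gives $\|\varphi'\|_{H^{3/2}(\partial B)}\lesssim L$.

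Put $\Lambda=\delta^{(\tilde\gamma-\gamma)/2-1}$, so that $1\le\Lambda\le\delta^{\gamma-1}\Lambda=\delta^{m-2}$. By (18) and (10),
$$\|\varphi^{(1)}\|_{1,-\gamma}\lesssim L\Lambda.$$

Write (18) as $-\operatorname{div}(a\nabla\varphi^{(1)}+a_1\nabla\varphi)=Q(\beta h+Sh)$. Differentiate it in $\theta$, and use (7) and $\|D\varphi\|_{1,-2}\lesssim\delta^{\gamma/2-1}\le\Lambda$. This gives $\|D\varphi^{(1)}\|_1\lesssim L\Lambda$. Then (20) gives
$$\|\partial_s\varphi^{(1)}\|_{H^{1/2}(\partial B)}\lesssim L^2\Lambda.$$

*The boundary value of $\varphi^{(2)}$.* At the wall, $\varphi^{(2)}=2\alpha\partial_s\varphi^{(1)}-(\alpha\partial_s)^2\varphi$. Substituting $\varphi''$ from the equation gives
$$\varphi^{(2)}|_{\partial B}=\alpha^2Qf/a^{ss}+O_{H^{1/2}}(L^2\Lambda).$$
The function $e_k=\zeta_k-M^{-1}Q(b\zeta_k)$ satisfies $Me_k=0$. By (2), $\langle Qe_k,\tilde g\rangle=E_k$. Set
$$v=\varphi^{(2)}-\sum_k(q_kf_k)|_{s=0}\,e_k.$$
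Then $\langle Q\varphi^{(2)},\tilde g\rangle=z^2E+\langle Qv,\tilde g\rangle$, and the boundary value of $v$ is $O_{H^{1/2}}(L^2\Lambda)$.

*Second-order bounds.* Commuting twice gives
$$Mv=\operatorname{div}(2a_1\nabla\varphi^{(1)}+a_2\nabla\varphi)+Q\big((\beta^2+S\beta)h+2\beta Sh+S^2f-2(Sb)\varphi^{(1)}-(S^2b)\varphi\big).$$
In $\|\cdot\|_{-1,\gamma}$, the term $Q(\alpha^2f'')$ is $\lesssim\delta^{m-3/2}\Theta$. By (7), all the other terms are bounded by a constant times
$$\|\varphi^{(1)}\|_{1,\gamma-2}+\|\varphi\|_{1,\gamma-4}+\|f\|_{1,\gamma-4}+\|f'\|_{1,\gamma-4}\lesssim L\delta^{m-2}.\tag{24}$$
So (10) gives $\|v\|_{1,\gamma}\lesssim L^2\delta^{m-2}+\delta^{m-3/2}\Theta$.

The integrand of (22) still vanishes at the wall, so we may apply $\tilde S$ to it again. The resulting terms, apart from $z^2E$, are bounded as follows.

- $|\langle Qv,\tilde g\rangle|\lesssim|z|^{-1}\|v\|_{1,\gamma}$, by (3).
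- $|\langle Q\varphi,\alpha^2\tilde g''\rangle|\le\|\varphi\|_{1,-\tilde\gamma}\|Q^*(\alpha^2\tilde g'')\|_{-1,\tilde\gamma}\lesssim\delta^{m-3/2}\Theta$.
- The remaining terms, and (22) itself, are $\lesssim|z|^{-1}L^2\delta^{m-2}$, by (3) and (24).

Since $z^2\partial_z^2=(z\partial_z)^2-z\partial_z$, this proves (23). ∎

By (4), $\int\Theta^2d\lambda\lesssim1$. Also $L\le\log(2+t)$, and $L$ is bounded in every $L^p$, $p<\infty$, on unit intervals. By (17), the integral of the right side of (23) is therefore
$$O\big(t^{1-m}\log^2(2+t)\big)\ \text{ if }m<1,\qquad O(1)\ \text{ if }m>1.\tag{25}$$

### Proof of part 3

Normalize $\|f\|_{H^2}=\|g\|_{H^2}=1$, and take $\tilde\gamma=\gamma$ and $Z=0$. The hypotheses of Lemma 7 follow from (10), (7) and the embedding $H^1(B)\subset L^2(r^{-2\gamma}dy)$.

By (10) and (7), $|E_k|\lesssim\|\zeta_k\|_{H^1}\lesssim|k|^{1/2}$. Hence
$$\int|E|\,d\lambda\lesssim\log(2+t)\sum_k|k|^{1/2}\big|f_k|_{s=0}\big|\lesssim\log(2+t).$$
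Now (15), (16) and (25) give the second line of (14) up to logarithms. These are absorbed by starting from a slightly larger $\gamma<\gamma_*$. ∎

### Proof of part 4

Let $\mu>0$, so that $\gamma_*=1$. Fix $1<\tilde\gamma<\min(2,\sqrt{1+\mu})$. Choose $\gamma<1$ so close to $1$ that $\tilde\gamma\le2\gamma$ and $m>1$. We first extend (10) modulo linear functions.

**Lemma 8.** There are $c_*>0$ and a radial cutoff $\chi_0$, equal to $1$ near $0$ and supported in $r^2\le c_*/2$, with the following property. If $z\notin\mathbb R\cup U$, $v\in H^1_0$ and $\|Mv\|_{-1,-\tilde\gamma}\le1$, then there is $\ell_0=\chi_0\sum_\pm d_\pm re^{\pm i\theta}$ with
$$\|v-\ell_0\|_{1,-\tilde\gamma}+|d_+|+|d_-|\lesssim1,\qquad d_\pm=0\ \text{ if }|c_{\pm1}|\le c_*.$$

*Proof.* For a multiplier with symbol $\mathfrak m$ as in (8), that estimate also holds with exponent $\tilde\gamma$, provided $\int Y=0$. Indeed,
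$$\nabla(\mathfrak m\hat Y)=\mathfrak m\nabla\hat Y+\sum_jp_j\nabla\mathfrak m\int_0^1(\partial_j\hat Y)(\tau p)\,d\tau.$$
By (8) with $\delta=0$, multiplication by $\mathfrak m$ or $p_j\nabla\mathfrak m$ is bounded on $\dot H^{\tilde\gamma-1}$. The dilation has norm $\tau^{\tilde\gamma-2}$ there, which is integrable. This gives the bound with weight $r^{\tilde\gamma}$, and adding the $L^2$ bound gives it with weight $\rho^{\tilde\gamma}$.

If $\delta$ is bounded below, (10) proves the lemma with $\ell_0=0$. So we may assume that $z$ is large or is near one of finitely many points $k\sigma$.

By (10), $\|v\|_{1,1-\tilde\gamma}\lesssim1$. We may therefore replace $v$ by $\chi_0v$, and $\mathcal A$ by $\mathcal A^0$, with bounded errors. As in Step 1, test against $(\mathcal A^0)^{-1}\operatorname{div}_yY$, where $\int Y=0$. By duality there is a linear function $\ell$ with
$$\|\rho^{-\tilde\gamma}\nabla_y(v-\ell)\|_{L^2(\mathbb R^2)}\lesssim1+\|Qv\|_{-1,-\tilde\gamma}.$$
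The left side also controls $|\nabla_y\ell|$.

For large $z$, the last term is absorbed using (7) and $q_{\pm1}=O(r^2/|z|)$.

For $z$ near $k\sigma$, the proof of (13) works with exponent $-\tilde\gamma$, because $\int\nabla_y\xi=0$ and $\tilde\gamma^2<k^2+\mu$. With (11) it gives $\|P_kv\|_{1,-\tilde\gamma}\lesssim1$, so the last term is bounded. Then $P_k\ell=P_kv-P_k(v-\ell)$ has bounded norm and can be dropped from $\ell$. Taking $c_*$ small finishes the proof. ∎

Normalize $\|f\|_{H^3}=\|g\|_{H^2}=1$. Put
$$\ell=\mu^{-1}\chi_0\,y\cdot\nabla_yf|_{y=0},\qquad\tilde f=f-b\ell,\qquad\tilde\varphi=\varphi-\ell.$$
By Sobolev embedding, $\|r^{-\tilde\gamma}\nabla^i\tilde f\|\lesssim1$ for $i\le2$. Moreover,
$$M\tilde\varphi=Q\tilde f-\mathcal A\ell,\qquad(RDf,g)=(R_0D\tilde f,g)-\langle Q\tilde\varphi,\tilde g\rangle.$$
By (15), the free term now contributes $O(t^{-2})$.

At each $z$, apply Lemma 8 to $\tilde\varphi$ and freeze the resulting $\ell_0$. Then $\tilde\varphi-\ell_0$ and $\tilde f$ satisfy the hypotheses of Lemma 7, with
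$$Z^s=-\int_{-\infty}^s(\mathcal A\ell+M\ell_0)\,ds',\qquad Z^\theta=0.$$
Also $\partial_z^2\langle Q\ell_0,\tilde g\rangle=O(|z|^{-3})$. By (25), $\partial_z^2\langle Q\tilde\varphi,\tilde g\rangle-E$ is bounded in $L^1(d\lambda)$.

It remains to treat $E$. Apply part 3, with exponent $1/2$, to the datum $(1-\Pi)D(b\zeta_k)$. It shows that $E_k$ is $C^{1/2}$ near $z_k$ in the upper half-plane, with norm $O(|k|^{5/2})$. Together with $|E_k|\lesssim|k|^{1/2}$, this gives constants $d_k=O(1)$ such that
$$\int\Big|\frac{kE_k(z)}{z^2(z_k-z)}-\frac{d_k}{(z_k-z)(z-z_k+i)}\Big|\,d\lambda\lesssim|k|^{3/2}.$$
The subtracted terms are Laplace transforms of uniformly bounded functions of $t$. Finally, $\sum_k|k|^{3/2}\big|f_k|_{s=0}\big|\lesssim\|f\|_{H^3}$. Fourier inversion gives the last line of (14), and Theorem 1 is proved. ∎

## 8. The threshold and the examples

### Proof of Theorem 2

The condition $\Omega_c<2\Omega_w$ means that $\sigma>0$ or $\sigma<-2$. So $\sigma$ lies only in the band $k=1$, and some interval $(\sigma-\epsilon,\sigma)$ misses $\Sigma$.

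On this interval, $M(z)$ is a continuous family of Hermitian forms on $H^1_0$, each coercive up to a compact term. Its Morse index is finite and can change only at eigenvalues of $H$. It suffices to show that the index tends to infinity as $z\uparrow\sigma$.

Consider the dilation-invariant form
$$\mathfrak q(\zeta)=\int_{\mathbb R^2}\big(a_0\nabla_y\zeta\cdot\nabla_y\bar\zeta+\mu r^{-2}|P_1\zeta|^2\big)\,dy,$$
which is continuous on $\dot H^1(\mathbb R^2)$. For $\zeta$ as in (12) with $k=1$,
$$\mathfrak q(\zeta)=2\pi\int\big(|\xi_1'|^2+(1+\mu)|\xi_1|^2\big)\,ds.$$
This is negative for a suitable $\xi_1$. By density, $\mathfrak q$ is negative at some element of $C_c^\infty(\mathbb R^2\setminus0)$.

Shrinking this element gives infinitely many functions with supports in disjoint annuli. By (11), $\lim_{z\uparrow\sigma}\langle M(z)\zeta,\zeta\rangle<0$ for each sufficiently concentrated one. They are mutually $M(z)$-orthogonal, so the index tends to infinity. ∎

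### Proof of Theorem 3

**A perturbation principle.** Suppose $M(z):H^1_0\to H^{-1}$ is uniformly invertible for $z\notin\mathbb R$. Then there is no eigenfunction with zero angular mean. For nonreal eigenvalues this is immediate. If $Hw=\lambda w$ with $\lambda$ real and $rw\in L^2$, then $M(\lambda+i\varepsilon)Gw$ has modes
$$\frac{-i\varepsilon\,r^2w_k}{kV-\lambda-i\varepsilon}.$$
So it tends to $0$ in $L^2(\mathcal C)$, and $w=0$. Hence (H3) holds and $H\Pi=0$.

By Lemma 4, uniform invertibility survives perturbations of $(a,b)$ that are small in $C^0\times C^1$, uniformly in $\sigma$. It holds when $b=0$.

It also holds for rotation-invariant $(a,b)$ with $b$ of one sign, $\mu>-1$ and no eigenvalues. This is Proposition 6 with $U=\emptyset$, whose proof uses only the normal form. In that case $M$ is diagonal, and its $k$-th block depends only on $c_k$. So the bound is independent of $\sigma$.

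In all three cases $\Psi$ depends smoothly on the parameters, by the implicit function theorem. The construction of Section 2 can also be made smoothly in parameters.

**Case (a).** Here $b=O(\epsilon)$ in $C^1$, so the principle applies.

To find such domains, take $A+B=1$ with $A,B>0$ and $A\ne B$. Consider
$$\tfrac12(Ax_1^2+Bx_2^2)+\eta\operatorname{Re}(x_1+ix_2)^4,$$
whose Laplacian is $1$. On the unperturbed orbit at level $h$, the quartic has time average $\frac32h^2(A^{-1}-B^{-1})^2$. The period is the derivative of the enclosed area, so
$$\Omega'/\Omega=3\eta(A^{-1}-B^{-1})^2+O(\eta^2).$$
This is nonzero for small $\eta\ne0$. Take for $\mathcal O$ the region inside a level curve.

**Case (b).** Consider $F=2+\epsilon\Psi$. For $\epsilon=0$, the stream function is $\frac12(|x|^2-1)+\frac\eta3\operatorname{Re}(x_1+ix_2)^3$. The area enclosed at height $h$ above its minimum is $2\pi h+\frac43\pi\eta^2h^2+O(\eta^4)$.

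For $\eta=0$ the flow is radial. With $\omega_*=F(\Psi)$,
$$\Omega=\int_0^1\omega_*(\varsigma x)\,\varsigma\,d\varsigma.\tag{26}$$
This gives $\Omega'=\epsilon/4+O(\epsilon^2)$.

Therefore, for $\epsilon=\tau\eta^2$,
$$\Omega'=\eta^2\big(\tau/4-4/3+O(\eta)\big),$$
with all derivatives. So $a$ tends to the identity, and $b$ tends to the constant $\mu_0=24\tau/(3\tau-16)$. If $16/27<\tau<16/3$, then $\mu_0<-1$ and $\Omega_c/\Omega_w\to1$, so Theorem 2 applies. If $\tau<16/27$, then $-1<\mu_0<8$.

**Case (c).** By (26), the radial solution satisfies (H1) and (H2), with $\mu=8$. After the deformation, $x\mapsto-x$ is an involution that commutes with the flow and has no fixed point on any streamline. It therefore acts as $\theta\mapsto\theta+\pi$. All our arguments restrict to even modes.

**The limiting problems in (b) and (c) have no eigenvalues.** With $s=\log|x|$, both mode equations have the form
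$$-v''+k^2v+\vartheta\,\frac{\partial_s\omega_*}{\Omega-c}\,v=0,\qquad v\in H^1_0,\qquad\omega_*=2\Omega+\partial_s\Omega.$$
In (b), take $\Omega=|x|^2$ and $\vartheta=\mu_0/8$. In (c), take $\vartheta=1$ and $|k|\ge2$.

The case $\vartheta=0$ is trivial. Otherwise the imaginary part of the energy identity forces $c$ to be real. Square integrability of the vorticity then forces $v=0$ where $\Omega=c$.

Suppose $\vartheta>0$. The function $e^s(\Omega-c)$ solves the equation with $k=\vartheta=1$. By Jacobi's identity, that quadratic form is nonnegative on $H_0^1$ of each interval where $\Omega\ne c$. Hence
$$(1-\vartheta)\int|v'|^2+(k^2-\vartheta)\int|v|^2\le0,$$
so $v=0$.

Suppose $\vartheta<0$, so that we are in (b) with $-1<\mu_0<0$. If $c\notin(0,1)$, the potential $k^2+\mu_0r^2/(r^2-c)$ is positive, so $v=0$. If $c\in(0,1)$, it is positive on $r^2<c$. Then $v$ vanishes there, and everywhere by the last argument in Lemma 5.

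The perturbation principle now proves (b) and (c). It also gives the persistence of (a) and (b) under deformation. ∎

## References

1. J. Bedrossian, M. Coti Zelati, V. Vicol, *Vortex axisymmetrization, inviscid damping, and vorticity depletion in the linearized 2D Euler equations*, arXiv:1711.03668.
2. R. Beekie, S. Chen, H. Jia, *Optimal linear inviscid damping and vorticity depletion for non-monotonic shear flows*, arXiv:2610.08912.
3. J. Dahne, H. Jia, *Dynamics of the linearized two-dimensional Euler equation around the symmetric dipole*, arXiv:2611.35351.
4. E. Grenier, T. Nguyen, F. Rousset, A. Soffer, *Linear inviscid damping and enhanced viscous dissipation of shear flows by using the conjugate operator method*, J. Funct. Anal. (2020).
5. A. Ionescu, S. Iyer, H. Jia, *Linear inviscid damping and vorticity depletion for non-monotonic shear flows* (2024).
6. H. Jia, *Linear inviscid damping near monotone shear flows*, SIAM J. Math. Anal. (2020).
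7. Z. Lin, M. Xu, *Metastability of Kolmogorov flows and inviscid damping of shear flows*, arXiv:1707.00278.
8. Z. Lin, C. Zeng, *Instability, index theorem, and exponential trichotomy for linear Hamiltonian PDEs*, Mem. Amer. Math. Soc. (2022).
9. S. Ren, L. Wang, D. Wei, Z. Zhang, *Linear inviscid damping and vortex axisymmetrization via the vector field method*, J. Funct. Anal. (2023).
10. D. Wei, Z. Zhang, W. Zhao, *Linear inviscid damping for a class of monotone shear flow in Sobolev spaces*, arXiv:1509.08228.
11. D. Wei, Z. Zhang, W. Zhao, *Linear inviscid damping and vorticity depletion for shear flows*, arXiv:1704.00428.
12. D. Wei, Z. Zhang, H. Zhu, *Linear inviscid damping for the β-plane equation*, Comm. Math. Phys. (2020).
13. C. Zillinger, *Linear inviscid damping for monotone shear flows*, Trans. Amer. Math. Soc. 369 (2017), 8799–8855.
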